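# Positivity of the overlap in the Ising spin glass in a Gaussian magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the overlap distribution $P(q)$ of the nearest-neighbor Ising spin glass, with $\pm J$ or Gaussian couplings, in a Gaussian magnetic field. For every dimension, temperature and nonzero field strength, we prove that the weight of $P(q)$ below a strictly positive overlap is exponentially small in the volume. It follows that any two Gibbs states, and any two ground states, have a positive overlap. A lower bound, valid also in a uniform field, shows that the volume is the correct scale.

&nbsp;

A magnetic field breaks the symmetry $q\to -q$ of the overlap distribution of a spin glass. In mean-field theory it does more, and removes all overlaps below some $q_{min}>0$. For the Sherrington–Kirkpatrick (SK) model this is a theorem. Talagrand proved that overlaps below $q_{min}-\delta$ have exponentially small probability, and Chen extended the result [1]. These proofs rest on the Parisi solution.

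The short-range case is much less clear. Picco and Ritort [2] simulated the $4d$ $\pm J$ model in a field and found a long tail of $P(q)$ reaching negative overlaps. The field seemed less effective than the droplet picture [3] suggested, and their sizes could not decide the fate of the tail. Such tails have remained an obstacle in later simulations [4].

The rigorous results that we know do not control this tail. Talagrand's general positivity principle [5] gives $q\ge 0$ asymptotically after a random perturbation of the hamiltonian, with neither a positive threshold nor an exponential rate. For Gaussian couplings and fields, Aronow, Lopatto, Marinari and Parisi [6] obtain the Parisi law for overlaps in local windows, but in the limit $d\to\infty$. Itoi and Sakamoto [7] study the variance of the overlap in a Gaussian field at almost every value of the parameters.

Here we prove exponential positivity in every fixed dimension, at every temperature and without any perturbation. The $\pm J$ couplings of [2] are included. As in [6,7], the field is Gaussian. We first define the model and recall the predictions. We then prove the bound, apply it to infinite-volume states, and give a bound in the opposite direction.

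The spins $\sigma_i=\pm1$ sit on a periodic $d$-dimensional lattice of side $L\ge3$, with $N=L^d$ sites, and

$$H(\sigma)=-\sum_{(i,j)}J_{ij}\sigma_i\sigma_j-h\sum_i g_i\sigma_i . \tag{1}$$

The nearest-neighbor couplings are independent and have a common symmetric law satisfying

$$\mathbb E\,e^{zJ}\le e^{z^2/2}\qquad (z\in\mathbb R). \tag{2}$$

Both $J=\pm1$ and standard Gaussian couplings qualify, and (2) implies $\mathbb EJ^2\le1$. The $g_i$ are independent standard Gaussians, independent of $J$. A gauge transformation, which leaves overlaps unchanged, makes all the fields point up with amplitudes $h|g_i|$. The model of [2] has $g_i=1$ instead.

We write $\beta=1/T$ and $b=\beta h$. Let $F(J,g)=\log\sum_\sigma e^{-\beta H(\sigma)}$, and let $G_g$ be the Gibbs measure, with its dependence on $J$ understood. Two replicas have overlap $Q=\sigma\cdot\tau/N$. In a given sample the weight of the tail is

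$$W(q)=(G_g\otimes G_g)(Q\le q), \tag{3}$$

so that $\mathbb E\,W(q)=\int_{-1}^qP(q')\,dq'$.

In the SK model in a uniform field, below the de Almeida–Thouless line, $P(q)$ tends to a smooth density on an interval $[q_{min},q_{max}]\subset(0,1)$ together with an atom at each end. This has recently been proved [8]. In the droplet picture the field acts beyond a length

$$\xi\sim h^{-2/(d-2\theta)},\qquad \theta\le (d-1)/2, \tag{4}$$

and for $L\gg\xi$ the suppression of the tail was estimated in [2] as $\exp(-\beta\chi h^2L^d)$, where $\chi$ is the linear susceptibility. Our result assumes neither picture.

**Theorem.** *Let $d\ge1$, $h>0$ and $T>0$. There is $q_0=q_0(d,h,T)>0$ with the following property. For $0<\delta\le1$ put*

$$\ell=\Big\lceil\frac{32d}{h^2\delta^2}\Big\rceil,\qquad \rho=\frac{\delta^4}{8(512+T)(2\ell)^d},\qquad \rho'=\frac{\rho^2}{64\beta^2(d+h^2)} . \tag{5}$$

*For every $L\ge\ell$, outside a set of samples of probability at most $e^{-\rho'N}$,*

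$$W(q_0-\delta)\le e^{-\rho N}. \tag{6}$$

*In particular $\int_{-1}^{q_0-\delta}P(q)\,dq\le e^{-\rho N}+e^{-\rho'N}$. One may always take*

$$q_0=4^{-d-1}\,b^2\,e^{-8d\beta-4b}. \tag{7}$$

*For $T\le\min(1,h)$ one may instead take a $q_0>0$ which depends only on $d$ and $h$.*

Choosing $\delta<q_0$ shows that the whole tail $q\le0$ is exponentially small. For fixed $\delta$ and weak fields, (6) bounds the weight of $Q\le-\delta$ by $\exp[-c\,(L/\xi)^d]$ with $\xi=h^{-2}$. This is the length (4) at the largest allowed value of $\theta$.

The proof uses two standard inequalities [9]. Let $D(\mu|\nu)$ denote relative entropy. The first is

$$\mathbb E_\mu f\le D(\mu|\nu)+\log\mathbb E_\nu e^{f}. \tag{8}$$

For the second, let the variables $x_k$ be independent under $\nu$, each obeying (2), and let $f$ be $a_k$-Lipschitz in $x_k$. Then

$$\log\mathbb E_\nu e^{z(f-\mathbb E_\nu f)}\le z^2A,\qquad A=\sum_ka_k^2 . \tag{9}$$

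Indeed, for one variable $x$ with an independent copy $x'$, Jensen's inequality and symmetry bound the expectation by

$$\mathbb E\cosh z\big(f(x)-f(x')\big)\le\mathbb E\cosh za(x-x')\le e^{z^2a^2}.$$

The general case follows by integrating one variable at a time. Optimizing over $z$ in Markov's inequality and in (8), we find that any $f$ obeying (9) satisfies

$$\nu(f\ge\mathbb E_\nu f+u)\le e^{-u^2/4A}\quad(u>0),\qquad \mathbb E_\mu f\le\mathbb E_\nu f+2\sqrt{A\,D(\mu|\nu)} . \tag{10}$$

We now introduce a repulsion between the replicas, as in the coupled-replica method of [10]. The two replicas share the couplings but have fields $g$ and $g'$. These are jointly Gaussian standard vectors with $\mathbb E\,g_ig'_j=t\,\delta_{ij}$, $0\le t\le 1$. For $\lambda>0$ define

$$\Phi=\log\sum_{\sigma,\tau}G_g(\sigma)G_{g'}(\tau)\,e^{-\lambda\sigma\cdot\tau},\qquad \psi(t)=\mathbb E\,\Phi, \tag{11}$$

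and the probability measure $\pi(\sigma,\tau)=G_g(\sigma)G_{g'}(\tau)e^{-\lambda\sigma\cdot\tau-\Phi}$. The tail is controlled by $\psi(1)$. Our first step compares it with $\psi(0)$, where the fields are independent.

**Lemma 1.** *For $0<\lambda\le1/4$, and with either choice of $q_0$ in the theorem,*

$$\psi(1)\le\psi(0)-\lambda q_0N .$$

The proof exchanges clusters between two copies, a move known from disagreement percolation and from Houdayer's algorithm [11]. The monotonicity it produces is akin to Hu's covariance inequality for convex functions of a Gaussian vector [12].

*Proof.* The normalizations of $G_g$ and $G_{g'}$ have no mixed derivative in $g_i,g_i'$. Gaussian interpolation therefore gives

$$\psi'(t)=\sum_i\mathbb E\,\frac{\partial^2\Phi}{\partial g_i\,\partial g_i'}=b^2\,\mathbb E\sum_i\mathrm{Cov}_\pi(\sigma_i,\tau_i). \tag{12}$$

Fix the disorder. Draw $(\sigma^1,\tau^1)$ and $(\sigma^2,\tau^2)$ independently from $\pi$, and write $\langle\cdot\rangle$ for the average. Put

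$$S=\frac{\sigma^1+\sigma^2}2,\quad X=\frac{\sigma^1-\sigma^2}2,\quad S'=\frac{\tau^1+\tau^2}2,\quad Y=\frac{\tau^1-\tau^2}2 .$$

The sum of covariances in (12) equals $2\langle X\cdot Y\rangle$. Given $S,S',Y$, the support of $X$ is the fixed set $\{i:S_i=0\}$, and the weight of $X$ is proportional to

$$\exp\Big(2\beta\sum_{(i,j)}J_{ij}X_iX_j-2\lambda X\cdot Y\Big).$$

Split the support into connected components $C$, and let $w_C=\sum_{i\in C}X_iY_i$. Reversing $X$ on one component leaves the first term unchanged and changes the sign of $w_C$. Hence, given $X$ up to these reversals, the conditional mean of $w_C$ is $-|w_C|\tanh(2\lambda|w_C|)$. We obtain the identity

$$\sum_i\mathrm{Cov}_\pi(\sigma_i,\tau_i)=-2\Big\langle\sum_C|w_C|\tanh(2\lambda|w_C|)\Big\rangle . \tag{13}$$

Let $A_i$ be the event that $X_i\ne0$, $Y_i\neq0$, and $X_j=0$ at all neighbors $j$ of $i$. On this event $\{i\}$ is a component with $|w_C|=1$. Keeping only these terms,

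$$\psi'(t)\le-2\tanh(2\lambda)\,b^2N\,p(t),\qquad p(t)=\mathbb E\langle\mathbf 1_{A_i}\rangle . \tag{14}$$

It remains to bound $p(t)$ from below. Given all the other spins, the pair $(\sigma_i^2,\tau_i^2)$ takes the value $(-\sigma_i^1,-\tau_i^1)$ with probability at least $\frac14e^{-2M}$, where

$$M=\Big|\beta\sum_jJ_{ij}\sigma^2_j+bg_i\Big|+\Big|\beta\sum_jJ_{ij}\tau^2_j+bg'_i\Big|+\lambda .$$

Since $\sigma^1$ and $\sigma^2$ are independent and identically distributed, they agree on the $2d$ neighbors of $i$ with probability at least $4^{-d}$. Also $M\le2\beta\sum_j|J_{ij}|+b|g_i|+b|g_i'|+\lambda$. Jensen's inequality in the disorder gives

$$p(t)\ge4^{-d-1}e^{-8d\beta-4b-2\lambda}.$$

Since $2\tanh(2\lambda)e^{-2\lambda}\ge\lambda$, integrating (14) proves the lemma with the value (7).

Now let $T\le\min(1,h)$, so that $\beta\ge1$ and $b\ge1$. Consider the samples in which

- $|J|\le2$ on every bond touching a neighbor of $i$;
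- $hg_j\ge4d+1$ and $hg'_j\ge4d+1$ at every neighbor $j$ of $i$;
- $|\beta\sum_jJ_{ij}+bg_i|\le1$ and $|\beta\sum_jJ_{ij}+bg'_i|\le1$.

Each bond meets the first condition with probability at least $3/4$. The third condition puts $(g_i,g_i')$ in a square of side $2/b$ contained in $[-4d/h-1,\,4d/h+1]^2$. So for $0\le t\le\frac12$ these samples have probability at least $c/b^2$, with $c=c(d,h)>0$.

In such a sample, each of the $8d$ spins $\sigma_j^1,\sigma_j^2,\tau_j^1,\tau_j^2$ feels a positive local field, whatever the other spins are. They all equal $+1$ with probability at least $2^{-8d}$, and in that case $M\le3$. Thus $b^2p(t)\ge2^{-8d-2}e^{-6}c$ on $[0,\frac12]$. Integrating (14) gives a $q_0$ independent of $T$. ∎

The second step shows that, in independent fields, the repulsion gains almost nothing. It is a version of the Imry–Ma argument as applied to spin glasses by Fisher and Huse [3,13]. It uses the known fact that symmetric couplings on a surface change the free energy by fluctuations of at most the square root of its area [14]. The additional point is that the estimate must cover all configurations of small free-energy cost, not only the typical ones.

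**Lemma 2.** *Let $L\ge\ell$, $V=(2\ell)^d$ and $\lambda=\delta^3/[(512+T)V]$. Then $\psi(0)\le\frac34\lambda\delta N$.*

*Proof.* Draw $J,g,g'$ independently, and then draw $(\sigma,\tau)$ from $\pi$. Put $v=-\tau$ and $K=\mathbb E\,D(\pi|G_g\otimes G_{g'})$. By the definition of $\pi$,

$$\psi(0)=\lambda\,\mathbb E\,v\cdot\sigma-K . \tag{15}$$

We bound $\mathbb E\,v\cdot\sigma$ in terms of $K$.

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^N$. The number $K$ is the relative entropy of the joint law of $(J,g,g',\sigma,\tau)$ with respect to the same law at $\lambda=0$. Under the latter, $(g,\sigma)$ is independent of $v$ given $J$. Discarding $g'$ and using the chain rule, we get

$$\mathbb E\,D\big(\mathrm{law}(g|J,v)\,\big|\,\gamma\big)+\mathbb E\,D\big(\mathrm{law}(\sigma|J,v,g)\,\big|\,G_g\big)\le K . \tag{16}$$

Fix $x>0$ and apply (8) to the function $bx\,v\cdot\sigma$, given $(J,v,g)$. This yields

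$$bx\,\mathbb E\,v\cdot\sigma\le K+\mathbb E\big[F(J,g+xv)-F(J,g)\big].$$

The bracket is $2b$-Lipschitz in each $g_i$. By (10), applied given $(J,v)$, and (16), we can replace $g$ by a standard Gaussian vector $\tilde g$ independent of $(J,v)$:

$$bx\,\mathbb E\,v\cdot\sigma\le K+4b\sqrt{NK}+\mathbb E\big[F(J,\tilde g+xv)-F(J,\tilde g)\big]. \tag{17}$$

To bound the last term, divide the lattice into rectangular blocks $B$ with sides between $\ell$ and $2\ell$. Each block has at most $V$ sites, and at most $dN/\ell$ bonds join different blocks. For a fixed field vector $y$, let $\bar F(J,y)$ be the average of $F(J,y)$ over the couplings on these bonds.

If $J$ and $y\sim\gamma$ are independent, then $F-\bar F$ has mean zero and obeys (9) with $A=\beta^2dN/\ell$. This is seen by conditioning on $y$ and on the remaining couplings. For $y=\tilde g+xv$, the law of $y$ given $J$ is a mixture of Gaussians shifted by vectors of length $x\sqrt N$. By convexity, the law of $(J,y)$ then has relative entropy at most $x^2N/2$ with respect to the independent one. So (10) gives

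$$\mathbb E\,F(J,\tilde g+xv)\le\mathbb E\,\bar F(J,\tilde g+xv)+\beta xN\sqrt{2d/\ell}. \tag{18}$$

Let $s_i=\pm1$ be constant on each block. The change of variables $\sigma_i\to s_i\sigma_i$ turns the field $y$ into $sy=(s_iy_i)$. Among the couplings, it changes only the signs of some that join different blocks. Since their law is symmetric, $\bar F(J,sy)=\bar F(J,y)$. Choose the block signs by independent fair coin tosses. As $s\tilde g$ is again standard Gaussian and independent of $(J,v,s)$,

$$\mathbb E\,\bar F(J,\tilde g+xv)=\mathbb E\,\bar F(J,\tilde g+xsv).$$

Given $(J,v)$, the blocks of $y=\tilde g+xsv$ are independent. In block $B$ the density with respect to $\gamma$ is $e^{-x^2|B|/2}\cosh\big(x\sum_{i\in B}v_iy_i\big)$. The square of this density has $\gamma$-mean $\cosh(x^2|B|)$. By Jensen's inequality the total relative entropy is at most

$$\sum_B\log\cosh(x^2|B|)\le x^4VN/2 .$$

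The function $\bar F$ is $b$-Lipschitz in each $y_i$, and $\mathbb E\bar F(J,\tilde g)=\mathbb EF(J,\tilde g)$. One more use of (10) gives

$$\mathbb E\,\bar F(J,\tilde g+xsv)\le\mathbb E\,F(J,\tilde g)+bx^2N\sqrt{2V}. \tag{19}$$

With $k=K/N$, inequalities (17)–(19) combine into

$$\frac{\mathbb E\,v\cdot\sigma}{N}\le\frac1h\sqrt{\frac{2d}\ell}+x\sqrt{2V}+\frac{4\sqrt k}{x}+\frac{k}{bx}. \tag{20}$$

The first term is at most $\delta/4$ by the choice of $\ell$. Take $x=\delta/(4\sqrt{2V})$, so that the second equals $\delta/4$. The third is at most

$$\frac\delta4+\frac{16k}{\delta x^2}=\frac\delta4+\frac{512\,Vk}{\delta^3}.$$

Since $\sqrt{2V}\ge2\sqrt\ell\ge 8/(h\delta)$, the fourth is at most $TVk$. Therefore $\mathbb E\,v\cdot\sigma\le\frac34\delta N+K/\lambda$, and (15) gives the lemma. ∎

*Proof of the theorem.* Take $\lambda$ as in Lemma 2, so that $\rho=\lambda\delta/8$, and set $g'=g$. By Markov's inequality,

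$$\log W(q_0-\delta)\le\Phi+\lambda(q_0-\delta)N .$$

The two lemmas give $\mathbb E\Phi=\psi(1)\le\lambda(\frac34\delta-q_0)N$. The right side above thus has mean at most $-2\rho N$. The function $\Phi$ is $4\beta$-Lipschitz in each coupling and $4b$-Lipschitz in each $g_i$. By (10), with $A=16\beta^2(d+h^2)N$, it exceeds its mean by $\rho N$ with probability at most $e^{-\rho'N}$. ∎

Because the cost in (6) is proportional to the volume, no boundary condition can compensate it, even one chosen with full knowledge of the sample. On $\mathbb Z^d$, let $Q_L$ be the overlap in the centered cube of odd side $L$. A ground state is a configuration whose energy cannot be lowered by flipping finitely many spins.

**Corollary.** *Fix $h>0$ and $T>0$. For almost every sample on $\mathbb Z^d$ the following hold.*

*(i) For every pair of Gibbs states $\mu,\mu'$ at temperature $T$, we have $\liminf_LQ_L\ge q_0$ almost surely under $\mu\otimes\mu'$.*

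*(ii) Every pair of ground states has $\liminf_LQ_L\ge q_0$, where $q_0=q_0(d,h)>0$ is the value independent of temperature.*

*Proof.* Make the cube periodic by using the couplings that leave it in the positive directions as closing bonds. For any boundary condition, the energy differs from the periodic energy $H$ by at most $R_L=2\sum|J_{ij}|$, summed over all bonds leaving the cube. By (2) and the Borel–Cantelli lemma, $R_L=o(N)$ almost surely. In the same way, (6) holds almost surely for all large $L$.

For (i), conditioning on the spins outside the cube gives

$$(\mu\otimes\mu')(Q_L\le q_0-\delta)\le e^{4\beta R_L-\rho N}$$

for all pairs of states at once. This is summable in $L$. Apply the Borel–Cantelli lemma again, and let $\delta\to0$ along a sequence.

For (ii), let $E_0=\min H$ and $U=F+\beta E_0$. Then $U$ is at most the entropy of $G_g$, and hence at most the sum of the one-spin entropies. The marginal of $\sigma_i$ is that of a single spin in a field $u=bg_i+c_i$, where $c_i$ does not depend on $g_i$. The entropy of such a spin has integral $\pi^2/6$ over $u\in\mathbb R$, and $bg_i$ has density at most $1/(b\sqrt{2\pi})$. So $\mathbb EU\le N/b$.

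Let $\rho_1$ be the value of $\rho$ at $T=1$. Choose an auxiliary temperature $T\le\min(1,h)$ so low that $1/b\le\rho_1/8$. Then $\rho\ge\rho_1$. The function $U$ is $2\beta$-Lipschitz in each coupling and $2b$-Lipschitz in each $g_i$. By (10), almost surely $U\le\rho_1N/4$ for all large $L$.

If two configurations have overlap at most $q_0-\delta$, then (6) gives $G_g(\sigma)G_g(\tau)\le e^{-\rho_1N}$. Since $G_g(\sigma)=e^{-\beta(H(\sigma)-E_0)-U}$, it follows that

$$H(\sigma)+H(\tau)-2E_0\ge\tfrac12T\rho_1N . \tag{21}$$

The restriction of a ground state to the cube has $H-E_0\le2R_L=o(N)$. So two ground states cannot satisfy (21) for large $L$. Let $\delta\to0$ as before. ∎

The symmetry of the couplings, used only in Lemma 2, is essential. For $d\ge3$ the ferromagnet in a weak Gaussian field has, at low temperature, two states with magnetizations close to $+1$ and $-1$ [15]. Their overlap is negative, so the corollary fails for that model.

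We turn to the bound in the opposite direction. It holds for the Gaussian field and also for the uniform field $g_i=1$ of [2]. Let $m(h)$ be the thermal and disorder average of $g\cdot\sigma/N$. Then

$$\log\mathbb E\,W(0)\ \ge\ \mathbb E\log W(0)\ \ge\ -\beta N\int_0^hm(h')\,dh'-b\sqrt N-\log2 . \tag{22}$$

The first inequality is Jensen's. For the second, let the subscript $0$ refer to zero field, so that $G_g(\tau)=G_0(\tau)\,e^{bg\cdot\tau-(F-F_0)}$. For each $\sigma$, the set $\{\tau:\sigma\cdot\tau\le0\}$ contains at least one member of every pair $\pm\tau$. Since $G_0$ is symmetric,

$$W(0)\ge\tfrac12\,e^{-(F-F_0)}\big\langle e^{-b|g\cdot\tau|}\big\rangle_0\ge\tfrac12\exp\big(-(F-F_0)-b\langle|g\cdot\tau|\rangle_0\big).$$

We have $\mathbb E\langle(g\cdot\tau)^2\rangle_0=N$. In the uniform case this holds because gauge symmetry gives $\mathbb E\langle\tau_i\tau_j\rangle_0=0$ for $i\neq j$. Also $\mathbb E(F-F_0)=\beta N\int_0^hm$. This proves (22).

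In linear response, $m=\chi h$, the leading term of (22) is $-\frac12\beta\chi h^2L^d$. So the tail cannot decay faster than the droplet estimate quoted after (4), whichever picture is correct. In a Gaussian field, (6) and (22) together show that $-\log\int_{-1}^0P(q)\,dq$ is exactly of order $L^d$.

Some questions remain open. The upper bound uses the Gaussian law of the field, and we have not proved it for a field of constant amplitude. Our constants are far too small to be compared with the lattices of [2]. The theorem also does not say whether $P(q)$ has one peak or two above $q_0$, so it does not decide whether a de Almeida–Thouless line exists.

In summary, in the short-range Ising spin glass in a Gaussian field the negative tail of $P(q)$ is a finite-size effect. It vanishes exponentially in the volume, in every dimension and at every temperature. The mean-field property $q_{min}>0$ therefore holds in finite dimensions, and it extends to all pairs of Gibbs states and of ground states.
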